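\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\Fix}{Fix}

\title{Commensurability of graphs of free abelian groups\\ and of coherent right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group which splits as a finite graph of finitely generated virtually abelian groups. When the cyclic subgroups of $G$ are virtual retracts, we describe its commensurability class by gluing equations. For virtually compact special groups we reduce these equations to a finite linear system, so that commensurability is decidable. This applies to all coherent right-angled Artin groups. For them the problem is polynomial in each fixed dimension, and PSPACE-hard in general.
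\end{abstract}

\section{Introduction}

Canonical splittings are useful because isomorphisms have to preserve them, which makes them a tool for classifying groups. Guirardel and Levitt \cite{GL} give two general constructions, the tree of cylinders and the compatibility JSJ tree. Beeker \cite{Bee} described the second one for $vGBS$ groups, the fundamental groups of finite graphs of finitely generated free abelian groups, and he showed that it cannot be computed. Here we use a different canonical object, the pattern formed by the edge groups and some of the vertex groups, to classify a large class of $vGBS$ groups up to commensurability. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

Basic examples are the right-angled Artin groups $A_\Gamma$ with $\Gamma$ chordal. By Droms \cite{Dr} these are exactly the coherent right-angled Artin groups. The commensurability results of Huang \cite{Hu} concern groups with finite outer automorphism group, and rely on quasi-isometric rigidity. In the coherent case quasi-isometry is too coarse: all trees of diameter at least $3$ give quasi-isometric groups \cite{BN}.

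Behrstock, Januszkiewicz and Neumann \cite{BJN} classified free products of abelian groups up to commensurability. Casals-Ruiz, Kazachkov and Zakharov treated the groups $A_\Gamma$ where $\Gamma$ is a tree of diameter $4$ \cite{CKZ1} or a path \cite{CKZ2}, and Tao \cite{Ta} treated tubular groups with one vertex and one loop. For arbitrary trees, \cite{CKZ2} gives linear conditions which are necessary for commensurability. Its authors ask whether such conditions are sufficient, and whether the method extends to higher dimension and yields an algorithm \cite[Section 1.3]{CKZ2}. We obtain necessary and sufficient linear conditions for coherent right-angled Artin groups of every dimension.

We first give a general criterion. A group has \emph{property (VRC)} if every cyclic subgroup is a retract of a subgroup of finite index. This holds whenever the group virtually embeds in a right-angled Artin group \cite[Corollary 1.6]{Mi}. A graph of virtually abelian groups with (VRC) is virtually abelian, or has a finite index subgroup with a splitting of a simple kind, which we call \emph{straight} (Proposition \ref{reduction}). Given two straight splittings, a \emph{state} is a rational linear isomorphism from a piece of the first to a piece of the second which respects the pattern of edge groups. A \emph{weighting} is a finitely supported measure on states which satisfies two families of gluing equations (Definition \ref{weighting}).

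\begin{theorem}\label{criterion}
The fundamental groups of two straight graphs of groups are commensurable if and only if there is a weighting.
\end{theorem}

There are in general infinitely many states, so this is not yet an algorithm. It becomes one for cubical groups. A group is \emph{compact special} if it is the fundamental group of a compact cube complex with a local isometry to a Salvetti complex \cite{HW}.

\begin{theorem}\label{special}
Consider the virtually compact special groups which split as finite graphs of finitely generated virtually abelian groups. There is an algorithm which, given finite presentations of two such groups, decides whether they are commensurable.
\end{theorem}

The algorithm solves an explicit linear system (Theorem \ref{linear}). For right-angled Artin groups we can estimate its complexity from both sides.

\begin{theorem}\label{raag}
Let $\Gamma$ and $\Gamma'$ be chordal graphs with at most $n$ vertices and with cliques of size at most $d$.
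\begin{enumerate}
\item One can decide in time $(n\cdot d!)^{O(1)}$ whether $A_\Gamma$ and $A_{\Gamma'}$ are commensurable.
\item If $d$ is not bounded, this problem is PSPACE-hard.
\end{enumerate}
\end{theorem}

Thus, unless $\mathrm P=\mathrm{PSPACE}$, coherent right-angled Artin groups have no complete commensurability invariant computable in polynomial time.

Building common covers from a solution of gluing equations goes back to Leighton \cite{Le}. The difficulty in higher rank is that edge groups of different ranks are nested in one another. We deal with it by making all the relevant centralizers connected in the covers, and then sliding edges from the largest groups to the smallest. The gluing equations also involve unknown scaling factors. In dimension two, \cite{CKZ1,CKZ2} remove these by summation, which leaves four unknowns for each pair of tori. In general we keep all the multilinear moments of the scaling factors, as in the linearization of Sherali and Adams \cite{SA}. We show that nothing is lost, since any positive solution is realized by scaling factors which take only two values.

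Some hypothesis is needed in Theorem \ref{special}: a construction of Levitt shows that commensurability of arbitrary $vGBS$ groups is undecidable (Section \ref{general}). We do not know whether the criterion of Theorem \ref{criterion} is decidable for all straight splittings, nor whether the problem of Theorem \ref{raag} belongs to PSPACE.

\section{Preliminaries}

Graphs of groups are finite, and may have loops and multiple edges. A \emph{cell} is a vertex or an edge. We write $Z_H(K)$ for the centralizer of $K$ in $H$, and $\chi$ for the Euler characteristic.

Suppose that two distinct edges $e$ and $e'$ of a graph of groups have ends at a vertex $v$, and that the group of $e$ is contained in the group of $e'$ inside the group of $v$. We may then \emph{slide} this end of $e$ along $e'$. A slide does not change the fundamental group \cite{Fo}.

\paragraph{Straight graphs of groups}

\begin{definition}
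A connected graph of groups $\A$ with at least one edge is \emph{straight} if
\begin{itemize}
\item the groups $A_c$ of its cells are subgroups of one finitely generated free abelian group $L$, and the edge maps are the inclusions,
\item whenever $v$ is an endpoint of $e$, the group $A_e$ is a proper direct summand of $A_v$.
\end{itemize}
We write $V_c=A_c\otimes\Q\subset L\otimes \Q$.
\end{definition}

For example, let $\Gamma$ be chordal and not complete. Its maximal cliques are the vertices of a tree in which the cliques containing a given vertex of $\Gamma$ form a subtree \cite{Ga}. Label each edge of this tree by the intersection of its endpoints. The corresponding subgroups of $L=\Z^{\Gamma}$ form a straight splitting of $A_\Gamma$.

The first step of the next proof is the easy direction of the characterization of (VRC) in \cite{MM}.

\begin{proposition}\label{reduction}
Let $G$ split as a finite graph of finitely generated virtually abelian groups. If $G$ has (VRC) and is not virtually abelian, then a finite index subgroup of $G$ has a straight splitting.
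\end{proposition}

\begin{proof}
In a group with (VRC), finitely generated virtually abelian subgroups are virtual retracts \cite[Proposition 1.5]{Mi}. So for each vertex group $G_v$ there is a finite index subgroup $K_v$ with a homomorphism to a free abelian group which is injective on $K_v\cap G_v$. Let $H$ be a normal subgroup of finite index contained in every $K_v$, and let $h:H\to L$ be its abelianization modulo torsion. Then $h$ is injective on each $H\cap G_v$ and, by normality, on all vertex stabilizers of $H$ in the Bass--Serre tree. Identify each stabilizer with its image $A_c$. The edge maps become inclusions.

Let $\hat A_c=L\cap V_c$, and choose $N\geq1$ with $N\hat A_c\subset A_c$ for all $c$. The stabilizers in $h^{-1}(NL)$ have images $A_c\cap NL=N\hat A_c$. After passing to this subgroup, the edge groups are direct summands of the vertex groups.

Suppose that $A_e=A_v$ for an endpoint $v$ of $e$. If $e$ is not a loop, collapse it. If it is a loop, delete it and replace $L$ and $A_v$ by $L\oplus\Z$ and $A_v\oplus\Z$. Each step removes an edge and preserves the fundamental group and the other conditions. Some edge remains at the end, since $G$ is not virtually abelian.
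\end{proof}

\paragraph{Centralizers}

From now on $\A$ is straight, with fundamental group $G$ and Bass--Serre tree $T$. A cell of $T$ above $c$ is denoted by $\tilde c$. Let $h:G\to L$ be the homomorphism which is the inclusion on vertex groups and kills the stable letters. It maps $G_{\tilde c}$ isomorphically onto $A_c$.

The \emph{closure} $\bar K$ of an elliptic subgroup $K$ is the pointwise stabilizer of its fixed tree $\Fix K$. We say that $K$ is \emph{closed} if $K=\bar K$. Stabilizers of cells are closed, and so are intersections of closed subgroups.

\begin{lemma}\label{centralizers}
Let $H$ have finite index in $G$, and let $K<G$ be elliptic.
\begin{enumerate}
\item The tree $\Fix K$ is a component of the preimage of the subgraph $\{c: h(K)\subset A_c\}$. Finite index subgroups of $K$ have the same fixed tree.
\item The group $Z_G(K)$ is the stabilizer of $\Fix K$. In particular it is the normalizer of $K$.
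\item The group $Z_H(K)$ is non-abelian if and only if $K$ fixes an edge. Its center is $H\cap\bar K$.
\item Hyperbolic elements have abelian centralizers. An abelian subgroup with no hyperbolic element is elliptic.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If $K$ fixes $\tilde v$, it fixes an edge $\tilde e$ at $\tilde v$ exactly when $h(K)\subset A_e$, because $h$ is injective on $G_{\tilde v}$. As $A_e$ is a summand of $A_v$, this condition is the same for a finite index subgroup of $K$.

2. The centralizer preserves $\Fix K$. Conversely, let $g$ preserve $\Fix K$ and let $k\in K$. Then $k$ and $gkg^{-1}$ fix a common vertex and have the same image under $h$, so they are equal.

3. The group $H_{\tilde v}=H\cap G_{\tilde v}$ fixes only $\tilde v$, so its centralizer is $G_{\tilde v}$. In particular $H_{\tilde v}$ and $H_{\tilde w}$ do not commute if $\tilde v\neq\tilde w$. Now $Z_H(K)$ contains $H_{\tilde v}$ for every $\tilde v\in\Fix K$, and it equals $H_{\tilde v}$ if $\Fix K=\{\tilde v\}$. This gives the first claim, and shows that the center lies in $\bar K$. Conversely $\bar K$ is abelian, and it has the same centralizer as $K$ by point 2.

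4. The centralizer $Z$ of a hyperbolic element acts on its axis by translations. The kernel of this action is elliptic and normal in $Z$, hence central by point 2. The quotient is cyclic, so $Z$ is abelian. An abelian subgroup with no hyperbolic element embeds in $L$ by $h$. So it is finitely generated, and fixes a vertex.
\end{proof}

Taking $K=1$ in point 3, we see that $G$ is not virtually abelian.

\begin{lemma}\label{euler}
Let $K$ be a closed subgroup which fixes an edge. Then $G_{\tilde c}/K$ is torsion-free for each cell $\tilde c$ of $\Fix K$. Moreover $-\chi(Z_G(K)/K)$ is the number of edges $e$ in the image of $\Fix K$ such that $A_e=h(K)$.
\end{lemma}

\begin{proof}
An elliptic element with a power in $K$ fixes $\Fix K$ pointwise, so it lies in $K$. Thus $Z_G(K)/K$ splits as a graph of free abelian groups $A_c/h(K)$ over the image of $\Fix K$. The vertex groups are non-trivial. Only the edges with trivial group contribute to $\chi$.
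\end{proof}

\paragraph{Walls and flats}

For a cell $c$, let $\A_c$ be the component containing $c$ of the subgraph $\{d:A_c\subset A_d\}$. Write $c\leq d$ if $d\in\A_c$. This is a preorder, and it induces a partial order on its equivalence classes. Vertices are maximal, and each is alone in its class.

A vertex $v$ is \emph{thin} if for some edge $e$ at $v$ the group $A_e$ has corank one in $A_v$ and contains the groups of all edges at $v$. Otherwise it is \emph{thick}. A thin vertex group is an HNN extension of $A_e$, which is why it will not be canonical.

A \emph{type} is the class of an edge or of a thick vertex. In the first case it is a \emph{wall type}. For a type $X$, the objects $A_X$, $V_X$ and $\A_X$ are well defined, and we let $\nu(X)$ be the number of cells in $X$. We denote by $[c]$ the class of $c$, except when $c$ is a thin vertex: then $[c]$ is the class of an edge $e$ as above. If $S$ is a wall type, every vertex of $\A_S$ meets an edge of $\A_S$. So for all cells $c$, thin or not,
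\begin{equation}\label{order}
c\in\A_S\iff S\leq[c].
\end{equation}

A \emph{wall} of $G$ is an edge stabilizer. A \emph{flat} is a wall or the stabilizer of a vertex above a thick vertex. The flat $G_{\tilde c}$ has \emph{type} $[c]$.

By Lemma \ref{centralizers}, the tree $\Fix G_{\tilde c}$ is a component of the preimage of $\A_c$. Hence $G_{\tilde c}\subset G_{\tilde d}$ implies $c\leq d$. Conversely, if $c\leq d$, then $G_{\tilde d}\cap h^{-1}(A_c)$ is the stabilizer of a lift of $c$. With Lemma \ref{euler} this gives the following facts.
\begin{itemize}
\item The type of a flat is well defined, and flats of the same type are conjugate.
\item A flat of type $X$ contains exactly one wall of each wall type $S\leq X$, and no other wall. We have $A_S=A_X\cap V_S$.
\item If $x$ is a flat of type $X$, then $|\chi(Z_G(x)/x)|=\nu(X)$.
\end{itemize}

Let $\A'$ be a second straight graph of groups. We use primes for the objects attached to it.

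\begin{proposition}\label{canonical}
Let $\theta:H\to H'$ be an isomorphism between finite index subgroups of $G$ and $G'$. There is a bijection $\theta_*$ from the flats of $G$ to the flats of $G'$ such that $\theta(H\cap x)=H'\cap\theta_*x$. Both $\theta_*$ and its inverse preserve walls and inclusions.
\end{proposition}

\begin{proof}
A flat $x$ is the closure of $H\cap x$. So it suffices to recognize the subgroups $H\cap x$ in the abstract group $H$.

We claim that $K<H$ is the intersection of $H$ with a wall if and only if $Z_H(K)$ is non-abelian with center $K$ and $\chi(Z_H(K)/K)\neq0$. By Lemma \ref{centralizers}, the first condition says that $K$ fixes an edge and $K=H\cap\bar K$. Then $Z_H(K)/K$ has finite index in $Z_G(\bar K)/\bar K$. By Lemma \ref{euler}, the second condition says that $\bar K$ is an edge stabilizer.

Now let $M$ be a maximal abelian subgroup of $H$, and consider the following property, in which centralizers are taken in $H$.
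\begin{quote}
$(*)$ Some subgroup $K$ of corank one in $M$ has a non-abelian centralizer and contains all the elements of $M$ with non-abelian centralizer.
\end{quote}
If $M$ contains a hyperbolic element, then $(*)$ holds, with $K$ the kernel of the action on the axis. The other maximal abelian subgroups are the groups $H_{\tilde v}$. A subgroup of $H_{\tilde v}$ has a non-abelian centralizer exactly when it fixes an edge at $\tilde v$. So $H_{\tilde v}$ satisfies $(*)$ if and only if $v$ is thin. The flats which are not walls thus correspond to the maximal abelian subgroups for which $(*)$ fails.
\end{proof}

\section{Commensurability of straight graphs of groups}

\subsection{Weightings}

A \emph{state} is a triple $\sigma=(X,X',f)$. Its \emph{source} $X$ is a type of $\A$, its \emph{target} $X'$ is a type of $\A'$, and $f:V_X\to V_{X'}$ is a linear isomorphism which maps the set of subspaces $\{V_S: S\leq X\text{ a wall type}\}$ onto the corresponding set for $X'$. Note that $X$ is a wall type if and only if $X'$ is. We then speak of a \emph{wall state}.

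We write $(S,S',g)\leq(X,X',f)$ if $S\leq X$, $S'\leq X'$ and $g$ is the restriction of $f$. For each wall type $S\leq X$ there is exactly one state below $\sigma$ with source $S$, and we denote it by $\sigma|_S$. The same holds for targets.

Let $J(\sigma)$ be the absolute value of the determinant of $f$ in bases of the lattices $A_X$ and $A_{X'}$, and put
$$\rho(\sigma)=J(\sigma)\,\frac{\nu(X)}{\nu(X')}.$$

\begin{definition}\label{weighting}
A \emph{weighting} is a non-zero, finitely supported function $m$ from the states to $\Q_{\geq0}$ such that, for every wall state $\tau=(S,S',g)$ and all types $X>S$ and $X'>S'$,
\begin{align}
\sum_{\sigma\geq\tau,\ \text{source }X}m(\sigma)&=m(\tau),\tag{W}\label{W}\\
\sum_{\sigma\geq\tau,\ \text{target }X'}\rho(\sigma)m(\sigma)&=\rho(\tau)m(\tau).\tag{W$'$}\label{W'}
\end{align}
\end{definition}

The definition is symmetric: exchanging $\A$ and $\A'$ replaces $f$ by $f^{-1}$ and $m$ by $m'=\rho m$. By \eqref{W}, the support of $m$ is closed under restriction.

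\subsection{Necessity}

Let $\theta:H\to H'$ be as in Proposition \ref{canonical}. If the flats $x$ and $\theta_*x$ have types $X$ and $X'$, the restriction of $\theta$ to $H\cap x$ induces, through $h$ and $h'$, a linear isomorphism $f_x:V_X\to V_{X'}$. The triple $(X,X',f_x)$ is a state. These states satisfy the hypotheses of the next proposition, which therefore proves one half of Theorem \ref{criterion}. The extra generality is used in Section \ref{cubical}.

\begin{proposition}\label{necessity}
Assume that a state $\sigma(x)$ is attached to each flat $x$ of $G$, so that
\begin{itemize}
\item $\sigma(x)$ has the same source, target and value of $J$ as $(X,X',f_x)$,
\item $\sigma(x)$ depends only on the $H$-conjugacy class of $x$,
\item $\sigma(x)\leq\sigma(z)$ whenever $x\subset z$.
\end{itemize}
Then there is a weighting supported on the states $\sigma(x)$.
\end{proposition}

\begin{proof}
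Given a state $\sigma$ with source $X$, choose a flat $x_0$ of type $X$. Let $m(\sigma)$ be the number of cosets $Hg$ such that $\sigma(gx_0g^{-1})=\sigma$. This does not depend on $x_0$. If $S<X$, we may choose the flat of type $S$ inside the flat of type $X$, and \eqref{W} follows. Define $m'$ in the same way in $G'$, attaching $\sigma(x)$ to $\theta_*x$. Then \eqref{W'} holds with $m'$ in place of $\rho m$. It remains to check that $m'=\rho m$.

Let $\sigma(x)=\sigma$ and $x'=\theta_*x$. The normalizer of $x$ is $Z_G(x)$, so the $H$-conjugacy class of $x$ contributes to $m(\sigma)$ the amount
$$[Z_G(x):Z_H(x)]=[x:H\cap x]\cdot p,$$
where $p$ is the index of $Z_H(x)/(H\cap x)$ in $Z_G(x)/x$. Similarly the class of $x'$ contributes $[x':H'\cap x']\cdot p'$ to $m'(\sigma)$. We have $[x':H'\cap x']=J(\sigma)[x:H\cap x]$. Moreover $\theta$ identifies $Z_H(x)/(H\cap x)$ with $Z_{H'}(x')/(H'\cap x')$, and comparing Euler characteristics gives $p\,\nu(X)=p'\nu(X')$. So the ratio of the two contributions is $\rho(\sigma)$.
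\end{proof}

\subsection{Sufficiency}

Fix a weighting $m$, with support $\Sigma$. For $\sigma=(X,X',f)\in\Sigma$ put
$$\Lambda_\sigma=2\bigl(A_X\cap f^{-1}(A_{X'})\bigr).$$
If $S\leq X$ is a wall type, then $\Lambda_\sigma\cap A_S=\Lambda_{\sigma|_S}$, since $A_S=A_X\cap V_S$ and similarly in $\A'$. The same definition for $\A'$ gives the lattices $f(\Lambda_\sigma)$. We identify them with the $\Lambda_\sigma$, and this is compatible with the inclusions.

A \emph{$\Sigma$-graph} is a finite graph $Y$, possibly disconnected, whose cells are labelled by elements of $\Sigma$, so that the label of an edge is a wall state below or equal to the labels of its endpoints. We regard it as a graph of groups, with the groups $\Lambda_\sigma$ and their inclusions. For a wall state $\tau\in\Sigma$, let $Y_\tau$ be the subgraph of cells with label $\geq\tau$. We say that $Y$ is \emph{linked} if every $Y_\tau$ is non-empty and connected. Let $\chi_\sigma(Y)$ be the number of vertices minus the number of edges with label exactly $\sigma$.

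\begin{lemma}\label{slides}
Let $Y$ and $Y'$ be linked $\Sigma$-graphs with $\chi_\sigma(Y)=\chi_\sigma(Y')$ for all $\sigma\in\Sigma$. Then every component of $Y$ has the same fundamental group as some component of $Y'$.
\end{lemma}

\begin{proof}
We use two moves. The first attaches a new vertex labelled $\tau$ to a vertex of $Y_\tau$, by a new edge labelled $\tau$. The second slides an edge labelled $\tau$ along another edge of $Y_\tau$. Both preserve the fundamental groups of the components and the numbers $\chi_\sigma$. They also keep the graph linked. For a slide, this is because any $Y_{\tau_0}$ containing the edge which moves contains the edge along which it moves.

Using the first move, we arrange that $Y$ and $Y'$ have equally many vertices with each label. They then have equally many edges with each label. Identify the vertex sets, respecting the labels.

We now treat the wall states $\tau$ one at a time, the larger ones first. Assume that $Y$ and $Y'$ have the same edges with label $>\tau$. These edges and the vertices with label $\geq\tau$ form a common subgraph. Choose one vertex in each of its components, say $w_0,\dots,w_k$, and slide the ends of the edges labelled $\tau$ to these vertices. Since $Y_\tau$ is connected, the edges labelled $\tau$ now form a connected graph on $w_0,\dots,w_k$. Choose a spanning tree of this graph. Slide the other edges along it until they are loops at $w_0$. Then slide the edges of the tree, in order of distance from $w_0$, until each joins $w_0$ to some $w_i$. The result depends only on the number of edges labelled $\tau$, so it is the same in $Y$ and in $Y'$. No other edge has moved. At the end, $Y=Y'$.
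\end{proof}

Put $n_\sigma=m(\sigma)/[A_X:\Lambda_\sigma]$. The corresponding number for $\A'$ is
$$n'_\sigma=\frac{\rho(\sigma)m(\sigma)}{[A_{X'}:f(\Lambda_\sigma)]}=\frac{\nu(X)}{\nu(X')}\,n_\sigma .$$
After rescaling $m$, all the $n_\sigma$ and $n'_\sigma$ with $\sigma\in\Sigma$ are integers at least $2$.

\begin{lemma}\label{cover}
There is a linked $\Sigma$-graph $Y$ such that the fundamental group of each component is isomorphic to a finite index subgroup of $G$, and such that for $\sigma\in\Sigma$ with source $X$,
$$\chi_\sigma(Y)=\begin{cases}-\nu(X)n_\sigma&\text{if $\sigma$ is a wall state,}\\ \phantom{-}\nu(X)n_\sigma&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
We build a finite cover of the graph of tori defined by $\A$. Let $v$ be a vertex, and let $\sigma\in\Sigma$ have source $[v]$.
\begin{itemize}
\item If $v$ is thick, put above $v$ a set of $n_\sigma$ vertices with label $\sigma$ and group $\Lambda_\sigma$.
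\item If $v$ is thin, write $A_v=A_{[v]}\oplus\Z t$. Put above $v$ one vertex with label $\sigma$ and group $\Lambda_\sigma\oplus\Z n_\sigma t$.
\end{itemize}
In both cases the indices of these groups in $A_v$ add up to $m(\sigma)$.

Consider an end at $v$ of an edge $e$ of type $S$. A vertex above $v$ with label $\sigma$ and group $\Lambda$ carries
$$[A_v:\Lambda+A_e]=[A_v:\Lambda]/[A_S:\Lambda_{\sigma|_S}]$$
half-edges above this end. Each has group $\Lambda_{\sigma|_S}$, and we label it $\sigma|_S$. There are at least two of them: if $v$ is thick, then $\Lambda\subset2A_v$ and $A_e$ is a proper summand, and if $v$ is thin, then $n_\sigma\geq2$. By \eqref{W}, for each $\tau\in\Sigma$ with source $S$ there are exactly $n_\tau$ half-edges labelled $\tau$ above each end of $e$. Any way of pairing them, for all $e$ and $\tau$, defines a finite cover. Call its underlying labelled graph $Y$.

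We next choose the pairings so that each $Y_\tau$ is connected. Let $\tau$ have source $S$. By \eqref{order}, the graph $Y_\tau$ is a union of components of the preimage of $\A_S$. So each of its components maps onto $\A_S$, and $Y_\tau$ depends only on the pairings of half-edges with label $\geq\tau$. Treating the larger states first, we choose the pairings with label $\tau$ so that $Y_\tau$ has as few components as possible.

Suppose that $Y_\tau$ has two components $C_1$ and $C_2$, and fix an edge $e$ of type $S$. Some edge $e_1$ of $C_1$ above $e$ does not separate $C_1$. Otherwise, collapsing the edges not above $e$ would turn $C_1$ into a non-trivial finite tree. A leaf would carry a single half-edge above $e$, contrary to the previous count. Let $e_2$ be any edge of $C_2$ above $e$. Both edges have label $\tau$, so we may exchange their terminal half-edges. This makes $C_1\cup C_2$ connected, a contradiction.

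Finally, at each vertex above a thin vertex, the incident edge groups lie in the factor $\Lambda_\sigma$ of $\Lambda_\sigma\oplus\Z$. We replace this vertex by a vertex with group $\Lambda_\sigma$ and an extra loop labelled $\sigma$. This does not change the fundamental group, and $Y$ is now a linked $\Sigma$-graph. Such a vertex and its loop cancel in $\chi_\sigma$. The other cells labelled $\sigma$ lie above the $\nu(X)$ cells of $X$, with $n_\sigma$ above each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Necessity is Proposition \ref{necessity}. Given a weighting, apply Lemma \ref{cover} to $\A$ and to $\A'$. Since $\nu(X)n_\sigma=\nu(X')n'_\sigma$, Lemma \ref{slides} gives isomorphic subgroups of finite index.
\end{proof}

\section{The case of compact special groups}\label{cubical}

\subsection{Rectangular splittings}

\begin{definition}
A straight graph of groups is \emph{rectangular} if each $V_c$ is given a basis $B_c$, so that $B_e\subset B_v$ whenever $v$ is an endpoint of $e$. The elements of these bases are called \emph{letters}.
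\end{definition}

The splitting of a coherent right-angled Artin group along its maximal cliques is rectangular.

In a rectangular graph of groups, the intersection of the spaces $V_c$ over a connected subgraph is spanned by letters which belong to all the corresponding $B_c$. This follows by adding one edge at a time. Hence, if $K<G_{\tilde c}$ is closed, then $h(K)\otimes\Q$ is spanned by a subset of $B_c$. In particular each type $X$ has a well defined basis $B_X$, and $B_S\subset B_X$ when $S\leq X$.

\begin{proposition}\label{rectangular}
A straight splitting of a compact special group $G$ admits a rectangular structure.
\end{proposition}

\begin{proof}
The group $G$ lies in a right-angled Artin group $A_\Gamma$, and acts cocompactly on a convex subcomplex $D$ of the universal cover of the Salvetti complex \cite{HW}. Call an element of $A_\Gamma$ \emph{pure} if it is conjugate to a non-trivial cyclically reduced element which is not a proper power and whose support is not a join. Every $g\neq1$ is a product $p_1^{k_1}\cdots p_r^{k_r}$ of positive powers of commuting pure elements, its \emph{pure factors}. We use two consequences of the centralizer theorem of Servatius \cite{Se}.
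\begin{itemize}
\item An element which commutes with $g$ commutes with its pure factors.
\item The centralizer of a pure element $p$ is a product $\langle p\rangle\times R$, and $R$ contains all its pure elements except $p^{\pm1}$.
\end{itemize}
By the second, commuting pure elements which are distinct up to inversion freely generate a free abelian group.

Each pure factor $p$ of an element $g\in G$ has a non-trivial power in $G$. Indeed, the projection onto $D$ commutes with $g$ and does not increase combinatorial distances. So $D$ contains a vertex $u\in A_\Gamma$ of minimal displacement, and $u^{-1}gu$ is cyclically reduced. For $k\geq0$ the vertex $p^ku$ lies on a combinatorial geodesic from $u$ to $g^ku$, hence in $D$. Two of these vertices are in the same $G$-orbit, which proves the claim.

Let $P_{\tilde c}$ be the set of pure elements with a non-trivial power in $G_{\tilde c}$. They commute pairwise. If $g\in G_{\tilde v}$, its pure factors commute with $G_{\tilde v}$, which is its own centralizer in $G$. So they lie in $P_{\tilde v}$. Applying this at both endpoints gives the same statement for an edge. For $p\in P_{\tilde c}$, put $h(p)=h(p^k)/k$, where $k>0$ and $p^k\in G_{\tilde c}$. These vectors form a basis of $V_c$ together with its negative, and they do not depend on the lift $\tilde c$. Fix a lexicographic order on $L\otimes\Q$, and let $B_c$ consist of the positive ones.
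\end{proof}

\subsection{The linear system}

Let $\A$ and $\A'$ be rectangular. A \emph{shape} is a state $s=(X,X',f)$ such that $f(B_X)=B_{X'}$. There are finitely many shapes. We write $B_s=B_X$.

We introduce an unknown $y(s,U)$ for each shape $s$ and each subset $U\subset B_s$. For every wall shape $t=(S,S',g)$, every $U\subset B_t$ and all types $X>S$ and $X'>S'$, consider the equations
\begin{align}
\sum_{s\geq t,\ \text{source }X}y(s,U)&=y(t,U),\tag{L}\label{L}\\
\sum_{s\geq t,\ \text{target }X'}\rho(s)\,y\bigl(s,U\cup(B_s\setminus B_t)\bigr)&=\rho(t)\,y(t,U).\tag{L$'$}\label{L'}
\end{align}
A rational solution is \emph{admissible} if it is not zero and if, for each shape $s$, the numbers $y(s,U)$ are all positive or all zero.

\begin{theorem}\label{linear}
The fundamental groups of two rectangular graphs of groups are commensurable if and only if the system \eqref{L}, \eqref{L'} has an admissible solution.
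\end{theorem}

For a shape $s=(X,X',f)$ and $\lambda\in\Q_{>0}^{B_s}$, let $s_\lambda$ be the state which sends each letter $a$ to $\lambda_af(a)$. We call such states \emph{monomial}. Put $\lambda^U=\prod_{a\in U}\lambda_a$, so that $\rho(s_\lambda)=\rho(s)\lambda^{B_s}$. We have $t_\mu\leq s_\lambda$ if and only if $t\leq s$ and $\lambda$ extends $\mu$.

\begin{lemma}\label{monomial}
If $G$ and $G'$ are commensurable, there is a weighting supported on monomial states.
\end{lemma}

\begin{proof}
Let $\theta:H\to H'$ be an isomorphism between finite index subgroups, and let $x$ be a flat of type $X$. Call a subspace of $V_X$ \emph{closed} if it is $h(K)\otimes\Q$ for a closed subgroup $K\subset x$. Closed subspaces are spanned by letters, and their intersections are closed. By Lemma \ref{centralizers}, the corresponding groups $H\cap K$ are exactly the subgroups of $H\cap x$ which are the centers of their centralizers in $H$. So $f_x$ induces a bijection between the closed subspaces for $x$ and those for $\theta_*x$.

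For $a\in B_X$, let $C(a)$ be the smallest closed subspace containing $a$. The \emph{block} of $a$ is the set of letters $b\in B_X$ with $C(b)=C(a)$. Let $C^-(a)$ be the sum of the closed subspaces properly contained in $C(a)$. It is spanned by the letters of $C(a)$ outside the block of $a$. The spaces $C(a)$ are exactly the closed subspaces which are not sums of smaller ones. So $f_x$ induces a bijection $\alpha\mapsto\alpha'$ between blocks, and isomorphisms between the quotients $C(a)/C^-(a)$, which have the blocks as bases. In other words, the matrix of $f_x$ is block triangular. Let $\delta_\alpha$ be the absolute value of the determinant of its diagonal block at $\alpha$.

Fix total orders on the letters of $\A$ and on those of $\A'$. Define a monomial map by sending each $\alpha$ to $\alpha'$ in increasing order, and multiplying the image of the first letter by $\delta_\alpha$. It has the same determinant as $f_x$ up to sign, and the same effect on closed subspaces. So it defines a state $\sigma(x)$, which depends only on the $H$-conjugacy class of $x$. If a wall $x$ is contained in a flat $z$, then each letter of $x$ has the same space $C(a)$, and hence the same block, in $x$ and in $z$. Therefore $\sigma(x)\leq\sigma(z)$, and Proposition \ref{necessity} applies.
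\end{proof}

\begin{lemma}\label{moments}
Let $B$ be a finite set, and let $R>1$ be rational. For any rational numbers $y(U)$, $U\subset B$, there is a unique function $w:\{R^{-1},R\}^B\to\Q$ such that
$$\sum_\lambda w(\lambda)\lambda^U=y(U)\quad\text{for all }U\subset B.$$
If all the $y(U)$ are positive, then $w$ is positive for all large $R$.
\end{lemma}

\begin{proof}
The matrix of this system is a tensor power of $\left(\begin{smallmatrix}1&1\\R^{-1}&R\end{smallmatrix}\right)$. Inverting it and writing $E=\{a:\lambda_a=R\}$, we find
$$w(\lambda)=\frac{R^{|B\setminus E|}}{(R-R^{-1})^{|B|}}\sum_{U\subset B}(-R)^{-|U\triangle E|}\,y(U).$$
The sum tends to $y(E)$ as $R$ tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $m$ be a finitely supported function on monomial states, and let
\begin{equation}\label{mom}
y(s,U)=\sum_\lambda m(s_\lambda)\lambda^U.
\end{equation}
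Consider the equations of Definition \ref{weighting} at a wall state $t_\mu$, and divide \eqref{W'} by $\mu^{B_t}$. They become
\begin{equation}\label{pointwise}
\sum_{\substack{s_\lambda\geq t_\mu\\ \text{source }X}}m(s_\lambda)=m(t_\mu),\qquad
\sum_{\substack{s_\lambda\geq t_\mu\\ \text{target }X'}}\rho(s)\lambda^{B_s\setminus B_t}m(s_\lambda)=\rho(t)m(t_\mu).
\end{equation}
Multiplying these by $\mu^U$ and summing over $\mu$ gives exactly \eqref{L} and \eqref{L'}. So a weighting as in Lemma \ref{monomial} yields an admissible solution.

Conversely, let $y$ be admissible. By Lemma \ref{moments}, for one large $R$ there is a non-zero function $m\geq0$ which satisfies \eqref{mom} and is supported on the states $s_\lambda$ with $\lambda\in\{R^{-1},R\}^{B_s}$. Fix $t$ and one of the equations \eqref{pointwise}. The difference of its two sides is a function of $\mu$ supported on $\{R^{-1},R\}^{B_t}$. By \eqref{L} or \eqref{L'}, its sum against every $\mu^U$ is zero. So it vanishes, by the uniqueness in Lemma \ref{moments}. At wall states which are not monomial, both sides of \eqref{W} and \eqref{W'} are zero. Thus $m$ is a weighting, and we conclude by Theorem \ref{criterion}.
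\end{proof}

\section{Algorithmic consequences}

\subsection{Decidability}

\begin{lemma}\label{lp}
The existence of an admissible solution can be decided in time polynomial in the size of the system.
\end{lemma}

\begin{proof}
Start with the set $\mathcal S$ of all shapes. Suppose that, for some $s\in\mathcal S$ and some $U$, every non-negative solution supported on $\mathcal S$ has $y(s,U)=0$. This can be tested by linear programming. Then remove $s$ from $\mathcal S$, and repeat. At each stage, every admissible solution is supported on $\mathcal S$. So there is none if $\mathcal S$ becomes empty. Otherwise, when the process stops, we have for each $s\in\mathcal S$ and each $U$ a non-negative rational solution supported on $\mathcal S$ with $y(s,U)>0$. Their sum is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Compact special groups have (VRC), and their finite index subgroups are compact special. By Propositions \ref{reduction} and \ref{rectangular}, each of the two groups has a finite index subgroup which is free abelian or has a rectangular splitting. We find one by enumerating in parallel the presentations of finite index subgroups, the free abelian groups and rectangular graphs of groups, and the isomorphisms between them. If one of the subgroups found is abelian, the groups are commensurable exactly when the other is abelian of the same rank. Otherwise apply Theorem \ref{linear} and Lemma \ref{lp}.
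\end{proof}

\begin{proof}[Proof of Theorem \ref{raag}, point 1]
The case of a complete graph is trivial. Otherwise the splittings along maximal cliques can be computed in polynomial time, and they have at most $2n$ cells. So there are at most $4n^2\,d!$ shapes, each with at most $2^d$ unknowns. There are $O(n)$ equations for each unknown. Since $J=1$ for every shape, the coefficients are ratios of integers at most $n$. Now apply Lemma \ref{lp}.
\end{proof}

\subsection{Hardness}

We first solve the system for a family of examples. Let $B$ be a finite set, and let $\C$ be a non-empty family of subsets of $B$, each with at least two elements. Call $\C$ \emph{rigid} if every permutation of $B$ which preserves $\C$ preserves each of its members. For $k:\C\to\Z_{>0}$, let $\Gamma(k)$ be the chordal graph made of a clique on $B$ and, for each $C\in\C$, of $k(C)$ further vertices adjacent exactly to $B\setminus C$.

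\begin{proposition}\label{split}
If $\C$ is rigid, then $A_{\Gamma(k)}$ and $A_{\Gamma(k')}$ are commensurable if and only if there is a function $y:2^B\to\Q_{>0}$ such that
\begin{equation}\label{potential}
y(U\cup C)=\frac{k(C)}{k'(C)}\,y(U)\quad\text{whenever }C\in\C\text{ and }U\cap C=\emptyset.
\end{equation}
\end{proposition}

\begin{proof}
Each group splits as a star with a thick center $\Z^B$ and thin leaves. The types are $B$ and the sets $B\setminus C$, ordered by inclusion, with $\nu(B\setminus C)$ equal to $k(C)$ or $k'(C)$. Put $r(C)=k(C)/k'(C)$ and $r(\emptyset)=1$.

Given an admissible solution, let $y(U)$ be the sum of the $y(s,U)$ over the shapes with source $B$. It is positive by \eqref{L}. By rigidity, these shapes map each $S=B\setminus C$ to itself. Sum \eqref{L} and \eqref{L'}, with $X=X'=B$, over the shapes $t$ from $S$ to $S$. We get $y(U)=\sum_ty(t,U)$ and $y(U\cup C)=r(C)\sum_ty(t,U)$, whence \eqref{potential}.

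Conversely, put $y(s,U)=y(U)$ if $s$ is an identity map, and $y(s,U)=0$ otherwise. Then \eqref{L} is clear. The non-trivial equations \eqref{L'} read
$$r(D)\,y\bigl(U\cup(C\setminus D)\bigr)=r(C)\,y(U),$$
where $D\in\C\cup\{\emptyset\}$, $D\subset C$ and $U\cap C=\emptyset$. Both sides are equal to $y(U\cup C)$.
\end{proof}

Let $\mathcal H$ be the graph with vertex set $2^B$ and with an edge labelled $C$ from $U$ to $U\cup C$ whenever $C\in\C$ is disjoint from $U$. The proposition says that the commensurability invariants in this family are the products of the $k(C)^{\pm1}$ along the closed walks of $\mathcal H$. For instance, if $C_3$ is the disjoint union of $C_1$ and $C_2$, then $k(C_1)k(C_2)/k(C_3)$ is an invariant. In general the closed walks can simulate a computation.

\begin{proof}[Proof of Theorem \ref{raag}, point 2]
The following problem is PSPACE-complete \cite{HD,BC}. We are given a graph with vertex set $W$, and two non-empty independent sets $I_0,I_1\subset W$. A \emph{move} replaces one vertex of an independent set by a neighbor, so that the set remains independent. The question is whether some sequence of moves leads from $I_0$ to $I_1$.

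A pair $(P,Q)$ of subsets of $W$ defines a \emph{transition}, which joins $U\subset W\setminus Q$ to $U'\subset W\setminus P$ whenever $U\cup Q=U'\cup P$. We use the following transitions $t=(P_t,Q_t)$.
\begin{itemize}
\item For each edge $uv$, take $(N\setminus\{v\},N\setminus\{u\})$, where $N$ consists of $u$, $v$ and all their neighbors. It replaces $u$ by $v$ in the sets $U$ with $U\cap N=\{u\}$. On independent sets these are exactly the moves.
\item For $i=0,1$, take $t_i=(W,W\setminus I_i)$. It joins only $I_i$ to $\emptyset$.
\end{itemize}
The transitions define a graph $\mathcal G$ on $2^W$, in which $\emptyset$ meets only the edges $t_0$ and $t_1$. So $I_0$ and $I_1$ are related by moves if and only if some closed walk of $\mathcal G$ crosses the edge $t_1$ a non-zero number of times, counted with signs.

Let $M$ be the set of unordered pairs of transitions, possibly equal, and let $M_t\subset M$ consist of the pairs containing $t$. Put $B=W\sqcup M$, and let $\C$ consist of the sets $P_t\cup M_t$ and $Q_t\cup M_t$, which are pairwise distinct. Let $C_*=P_{t_1}\cup M_{t_1}$. Take $k$ equal to $1$, and $k'$ equal to $1$ except that $k'(C_*)=2$. Then \eqref{potential} has a positive solution if and only if every closed walk of $\mathcal H$ crosses edges labelled $C_*$ zero times, counted with signs.

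Intersecting with $M$ maps $\mathcal H$ to the graph $\mathcal M$ on $2^M$ whose edges go from $K$ to $K\sqcup M_s$. We claim that no edge of $\mathcal M$ meets other edges at both of its ends. Any two sets $M_r$ intersect. So another edge at $K$ would add a set $M_r$ disjoint from $K$, and another edge at $K\sqcup M_s$ would remove a set $M_t\subset K\sqcup M_s$, with $r,t\neq s$. But the pair $\{r,t\}$ lies in $M_t\setminus M_s\subset K$ and also in $M_r$, a contradiction.

Each component of $\mathcal M$ is therefore a star, whose edges all leave the center or all enter it. Taking complements in $B$ reverses the edges of $\mathcal H$ and preserves their labels. So we need only consider closed walks above a star whose edges leave the center. Start such a walk above the center. It is a sequence of pairs of steps, each of which adds one of the sets $P_t\cup M_t$, $Q_t\cup M_t$ and then removes one of the same two sets. Such a pair either backtracks or performs the transition $t$, in one direction or the other, on the part in $W$. Thus the walk gives a closed walk of $\mathcal G$, with the same count for $t_1$ as for $C_*$, up to sign. Conversely, every closed walk of $\mathcal G$ arises in this way from the star centered at $\emptyset$. Hence \eqref{potential} has a positive solution if and only if $I_0$ and $I_1$ are not related by moves.

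It remains to make $\C$ rigid. Call two elements of $B$ twins if they belong to the same members of $\C$. Adding a twin of an element does not change the sequences of labels and directions read along closed walks of $\mathcal H$. By adding $O(|B|^2)$ twins, we give the classes of twins distinct sizes. A permutation which preserves $\C$ permutes these classes, so it preserves each of them, and $\C$ is rigid. By Proposition \ref{split}, the groups $A_{\Gamma(k)}$ and $A_{\Gamma(k')}$ are commensurable if and only if $I_0$ and $I_1$ are not related by moves. The construction takes polynomial time, and PSPACE is closed under complement.
\end{proof}

\subsection{\texorpdfstring{Arbitrary $vGBS$ groups}{Arbitrary vGBS groups}}\label{general}

For comparison, we record that the method used by Levitt \cite{Lev} for the isomorphism problem also applies to commensurability.

\begin{proposition}
No algorithm decides whether two groups of the form $\Z^4\rtimes F_k$ are commensurable.
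\end{proposition}

\begin{proof}
It is undecidable whether a finitely presented group $Q=\langle x_1,\dots,x_n\mid r_1,\dots,r_l\rangle$ is trivial. Replacing $Q$ by $Q*Q$, we may assume that $n\geq2$ and that $Q$ is trivial or infinite. Embed $F_n\times F_n$ in $GL_4(\Z)$. Let $P<F_n\times F_n$ be generated by the elements $(x_i,x_i)$ and $(1,r_j)$, and let $k=3n+l$. Define two actions of $F_k$ on $\Z^4$. The first sends a basis to the generators of $P$ followed by $2n$ trivial elements. The second sends it to $n+l$ trivial elements followed by the standard generators of $F_n\times F_n$.

If $Q$ is trivial, then $P=F_n\times F_n$. The two tuples are Nielsen equivalent, and the semidirect products are isomorphic. Conversely, an isomorphism between finite index subgroups preserves their largest normal abelian subgroups, and the groups of automorphisms induced on these by conjugation. So it makes $P$ commensurable with $F_n\times F_n$. This is impossible if $Q$ is infinite, since $P$ is then free or not finitely presented \cite{Gr}.
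\end{proof}

\end{document}
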